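\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\En}{En}
\newcommand{\step}[1]{\par\vspace{7pt}\emph{#1}\quad}

\begin{document}

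\title{\Large RECURRENCE ALONG QUADRATIC IP-POLYNOMIALS IN ARBITRARY ABELIAN GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a probability-preserving action of an Abelian group $G$, and let $v(\alpha)=\sum_{i\in\alpha}g_i+\sum_{i<j\in\alpha}g_{ij}$ be a $G$-valued VIP-system of degree two. We prove that every set $E$ of positive measure satisfies $\mu(E\cap T^{v(\alpha)}E)>c$ for some non-empty $\alpha\subseteq\{1,\ldots,r\}$, where $r$ and $c>0$ depend only on $\mu(E)$. No finite generation is assumed. In particular, the return times in the Furstenberg--S\'ark\"ozy Theorem for squares form an IP$_r^\ast$ set, and the quadratic two-letter case of Bergelson's density polynomial Hales--Jewett conjecture holds in its weakened form modulo any integer. The limiting operators in this problem need not be positive. We use a notion of satedness to reduce to Gaussian and Poisson limit laws, which can be handled explicitly.
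\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be an Abelian group and $T:G\curvearrowright(X,\mu)$ a probability-preserving action. Call a $G$-valued function $v$ of finite sets $\alpha\subseteq\bbN$ \textbf{quadratic} if
\begin{equation}\label{eq:vip}
v(\alpha)=\sum_{i\in\alpha}g_i+\sum_{i,j\in\alpha,\ i<j}g_{ij}
\end{equation}
for some $g_i,g_{ij}\in G$. These are the VIP-systems of degree at most two introduced by Bergelson, Furstenberg and McCutcheon~\cite{BFM}. The basic example is $v(\alpha)=(\sum_{i\in\alpha}n_i)^2$ in $\bbZ$.

For linear patterns, recurrence needs no finite generation. This is so in the IP Szemer\'edi Theorem of Furstenberg and Katznelson~\cite{FK}, and in Austin's theorem on commuting actions of an amenable group~\cite{Aus}. For polynomial patterns, norm convergence is available in similar generality~\cite{ZK}, but even single recurrence has required further hypotheses. It was proved in~\cite{BFM} when the derivatives of $v$ lie in a finitely generated group, and De and Saikh~\cite{DS} have extended this to minimax groups. Both proofs show that weak IP-limits of $T^{v(\alpha)}$ are orthogonal projections, and so they give the lower bound $\mu(E)^2-\eps$. Zelada~\cite{Zel26} has shown that this bound fails for general quadratic $v$, disproving a conjecture of Bergelson and McCutcheon. He also proves recurrence for sets of measure $1/2$. Our main result covers all sets of positive measure.

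\begin{thmA}
For every $\delta>0$ there are $r\in\bbN$ and $c>0$ with the following property. For all $G$, $T$ and $v$ as above, and every $E\subseteq X$ with $\mu(E)\geq\delta$, some non-empty $\alpha\subseteq\{1,\ldots,r\}$ satisfies
\[\mu(E\cap T^{v(\alpha)}E)>c.\]
\end{thmA}

We deduce this from a finite statement. Let $\Delta_n$ be the collection of subsets of $\{1,\ldots,n\}$ of size one or two, and let $\langle\alpha\rangle\in\bbZ^{\Delta_n}$ be the indicator function of those contained in $\alpha$.

\begin{thmB}
Let $L\geq2$ and $\delta>0$. If $n$ is large enough, then every subset of $(\bbZ/L\bbZ)^{\Delta_n}$ of density at least $\delta$ contains $y$ and $y+\langle\alpha\rangle$ for some $y$ and some non-empty $\alpha$.
\end{thmB}

A subset of an Abelian group is IP$_r^\ast$ if it contains a non-empty sub-sum of every list of $r$ elements. The following are special cases of Theorem A.

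\begin{cor*}
Let $\delta$, $r$ and $c$ be as in Theorem A.
\begin{enumerate}
\item[(1)] If $\mu(E)\geq\delta$, and $P:G'\to G$ is a polynomial map of Abelian groups with $\deg P\leq2$ and $P(0)=0$, then $\{h\,|\ \mu(E\cap T^{P(h)}E)>c\}$ is {\rm IP}$_r^\ast$. This applies in particular to $P(n)=n^2$ on $\bbZ$.
\item[(2)] For every $L\geq2$, every subset of $(\bbZ/L\bbZ)^{r\times r}$ of density at least $\delta$ contains two matrices which differ by $1_{\alpha\times\alpha}$ for some non-empty $\alpha$. \qed
\end{enumerate}
\end{cor*}

Part (1) gives the quadratic single-recurrence case of Bergelson's question about an IP$_r^\ast$ polynomial Szemer\'edi Theorem; see the discussion around~\cite[Question 5.2]{Far}. Even for $P(n)=n^2$, one cannot replace $c$ with $\mu(E)^2-\eps$, however large $r$ is allowed to be~\cite{Zel24}. With $L=2$, part (2) is the two-dimensional case of the symmetric-difference problem studied in~\cite{Zel26}; see also~\cite{Alon}.

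Statements like these are known consequences of the density polynomial Hales--Jewett conjecture~\cite{Ber,BZ,Zel26}, whose colouring version is a theorem of Bergelson and Leibman~\cite{BL}. We do not prove that conjecture. Its first open case asks for two $\{0,1\}$-valued matrices that differ by $1_{\alpha\times\alpha}$ over the integers. We also obtain no explicit values for $r$ or $c$.

The obstruction to a Hilbert-space proof of Theorem B comes from characters given by quadratic forms of bounded rank, whose Gauss sums can be negative. A function may spread its Fourier mass over unboundedly many such characters, so one cannot simply pass to their common kernel. Our main technical result, Theorem~\ref{thm:red}, allows the sub-structure to vary from point to point. Given a function built from forms of one type, almost all of the space can be evenly covered by copies of itself, of large dimension, on which only simpler forms survive. Coverings of this general kind are familiar from the Polymath proof of the density Hales--Jewett Theorem~\cite{Pol}.

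To prove Theorem~\ref{thm:red} we borrow the strategy of satedness from~\cite{Aus}, with restrictions in place of extensions. An extremal argument gives a counterexample that no further restriction can improve, and so is orthogonal to every function for which the theorem is known. We prove the theorem for four structured classes, one of which requires a Poisson limit theorem. We then show that a function orthogonal to all four is asymptotically Gaussian, and cover the space by reweighting its limit law.

Several ingredients come from other subjects. Moments are expanded over isotropic subgroups, as in the work of Gross, Nezami and Walter on stabilizer states~\cite{GNW}. The terms are estimated using the state spaces of group codes of Forney and Trott~\cite{FT}. Step 3 of Proposition~\ref{prop:pseudo} follows the use of additive combinatorics in tolerant stabilizer testing~\cite{AD}. The r\^ole played by small cosets resembles that in global hypercontractivity~\cite{EKL}.

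It would be interesting to go beyond degree two. Biased polynomials then need not depend on boundedly many linear forms, and the relations among them are no longer described by subgroups. Does some form of Theorem~\ref{thm:red} still hold?

\section{Generalities on quadratic characters}

\subsection{Preliminaries}

We write $[n]:=\{1,\ldots,n\}$, $\bbT:=\mathbb{R}/\bbZ$, $e(t):=\exp(2\pi\mathrm{i}t)$ and $\hat{D}:=\Hom(D,\bbT)$. Bilinear pairings are extended to $n$-tuples by summing over coordinates. The \textbf{additive energy} $\En(\U)$ of a finite set is the number of solutions in $\U$ of $z_1+z_2=z_3+z_4$.

Most objects below depend on a suppressed index, along which the dimension $n$ tends to $\infty$. Limits, the symbols $O$, $o$ and $\gg$, and all assertions about such objects refer to a fixed non-principal ultrafilter on the indices. The modulus $L$, the finite groups $A$, $D$, $S$, and the integer $m$ stay fixed unless we say otherwise. If a quantity is $o(1)$ for each fixed value of a parameter, then it remains $o(1)$ when that parameter tends to its limit slowly enough.

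We use two results from the literature. The first combines the Balog--Szemer\'edi--Gowers Theorem~\cite[Section 2.5]{TV} with Ruzsa's theorem~\cite{Ruz}. The second is a form of hypercontractivity~\cite{AG}.

\begin{thm}\label{thm:bsg}
In Abelian groups of exponent dividing $L$, suppose that $|\U|=O(N)$ and $\En(\U)\gg N^3$. Then some coset of a subgroup of size $O(N)$ contains $\gg N$ elements of $\U$. \qed
\end{thm}

\begin{thm}\label{thm:hyp}
Let $\lambda$ be a probability measure on a finite Abelian group $D$ whose support contains $0$ and generates $D$. Then there is $s<2$ such that, for all $n$, convolution by $\lambda^{\otimes n}$ is a contraction from $L^s(D^n)$ to $L^2(D^n)$, both taken with the uniform probability measure. \qed
\end{thm}

\subsection{Types, cosets and flats}

Let $V_n:=(\bbZ/L\bbZ)^n$, and for $v\in V_n$ put $[v]:=(v\otimes v,v)$. For $V\leq V_n$, let $H(V)$ be the group generated by $\{[v]\,|\ v\in V\}$. Let $H_n:=H(V_n)$, with uniform probability measure $\mu$. We write its elements as $x=(X,x')$, so $X$ is a symmetric matrix. A character $\chi$ of $H_n$ is determined by the function $Q:V_n\to\bbT$ such that $\chi[v]=e(Q(v))$. The functions that arise are the polynomials of degree at most two with coefficients in $\frac1L\bbZ/\bbZ$ and no constant term.

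If $D$ is a finite Abelian group with $LD=0$, we identify $D^n$ with both $\Hom(V_n,D)$ and $V_n\otimes D$. Thus $a\in D^n$ is \textbf{onto} when its entries generate $D$.

\begin{dfn}
A \textbf{type} is a finite Abelian group $A$ together with a function $\phi=q+B(\,\cdot\,,a_0)$. Here $a_0\in A$, the map $q:A\to\frac1L\bbZ/\bbZ$ satisfies $q(ja)=j^2q(a)$ for $j\in\bbZ$, and $B(a,a'):=q(a+a')-q(a)-q(a')$ is bilinear and non-degenerate.
\end{dfn}

Given a type, each $b\in A^n$ gives the character $\chi_b$ with $Q=\phi\circ b$. For $c\in\ell^2(A^n)$, let
\[g_c:=\sum_bc(b)\chi_b,\]
and let $c^\circ$ be the restriction of $c$ to those $b$ which are onto. If $b$ is onto, then $\ker b$ is the radical of $B(b(\cdot),b(\cdot))$. In that case $\chi_{b'}=\chi_b$ exactly when $b'\in\Aut(A,\phi)b$. Hence $g_{c^\circ}$ is an orthogonal projection of $g_c$, which we call its \textbf{top part}, and $\|g_{c^\circ}\|_2=O(\|c\|)$.

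Next, fix $D$ as above and $d_0\in D$. For $z=(a,\xi)\in D^n\times D^n$, define
\[\partial_ax:=Xa+x'\otimes d_0\quad\hbox{and}\quad P_z:=\{x\in H_n\,|\ \partial_ax=\xi\}.\]
Call $\psi\in\Hom(D,\hat{D})$ \textbf{admissible} if $\langle d+d_0,\psi d\rangle=0$ for all $d\in D$.

\begin{lem}\label{lem:coset}
If the entries of $z$ generate $D'$, then $\mu(P_z)=O(|D'|^{-n})$. If $a$ is onto, then
\[\mu(P_z)=|D|^{-n}\sum_{\psi\ \mathrm{admissible}}e(\langle\xi,\psi a\rangle).\]
\end{lem}

\begin{proof}
Since $\partial_a[v]=v\otimes(a(v)+d_0)$, the homomorphism $\partial_a$ takes values in $D_1^n$, where $D_1:=a(V_n)+\bbZ d_0$. A character $\rho\in\hat{D_1}{}^n$ kills its image exactly when $\langle a(v)+d_0,\rho(v)\rangle=0$ for all $v$. Polarizing gives
\[\langle a(v),\rho(v')\rangle+\langle a(v'),\rho(v)\rangle=0.\]
These two identities show that $a(v)=0$ implies $\rho(v)=0$, so $\rho$ factors through $a$. This proves the formula, and shows that the image has bounded index in $D_1^n$. Finally, $D'\leq D_1$ whenever $P_z\neq\emptyset$.
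\end{proof}

A \textbf{block system} of order $m$ is a list of $m$ disjoint non-empty subsets of $[n]$. We identify it with the embedding $\pi:V_m\to V_n$ that sends the basis vectors to their indicator functions. It induces embeddings $H_m\to H_n$ and $D^m\to D^n$, also written $\pi$, and one has
\[\chi_b(\pi t)=\chi_{b\pi}(t),\qquad\partial_a(\pi t)=\pi\,\partial_{a\pi}t\qquad(t\in H_m).\]
A \textbf{flat} of order $m$ is a coset $\tau=x+\pi H_m$, identified with $H_m$ through this parametrization. Its uniform measure is $\mu_\tau$. The restriction of $g_c$ to $\tau$ is $g_{c_\tau}$, where
\begin{equation}\label{eq:restr}
c_\tau(l):=\sum_{b\pi=l}c(b)\chi_b(x).
\end{equation}

A \textbf{random block system} places each $i\in[n]$, independently and uniformly, in one of the $m$ blocks or in none. We ignore the event, of probability $o(1)$, that a block is empty.

A \textbf{ball} in $D^n$ is the set of $b$ such that $\psi b$ differs from a given $u\in\bbT^n$ in at most $t$ coordinates, where $\psi\in\hat{D}\setminus\{0\}$ and $t$ is fixed. A bounded complex measure $\sigma$ on $D^n$ is \textbf{diffuse} if $|\sigma|$ gives mass $o(1)$ to every ball.

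\begin{lem}\label{lem:equi}
If $\sigma$ is diffuse and $\pi,\pi'$ are independent random block systems of order $m$, then for all $l,l'\in D^m$ one has
\[\sigma\{b\,|\ b\pi=l,\ b\pi'=l'\}-|D|^{-2m}\sigma(D^n)\to0\quad\hbox{in probability}.\]
\end{lem}

\begin{proof}
Let $\Psi=(\psi_1,\ldots,\psi_{2m})$ be a character of $D^{2m}$ with some $\psi_j\neq0$. Then $\sfE\,e(\Psi(b\pi,b\pi'))$ is a product over $i\in[n]$. The modulus of the $i$th factor is bounded away from $1$ whenever $\psi_j(b_i)\neq0$. Applying this to $b-b'$ and using diffuseness gives $\sfE|\int e(\Psi(b\pi,b\pi'))\,\d\sigma(b)|^2\to0$. Now use Fourier inversion on $D^{2m}$.
\end{proof}

\section{Packings, reducibility and satedness}

An \textbf{$m$-packing} is a non-negative measure $\nu$ on flats of order $m$ which has total mass at least $1-1/m$ and satisfies $\int\mu_\tau\,\d\nu\leq\mu$. Any flat is a disjoint union of flats of a given smaller order. Thus an $M$-packing can be subdivided into an $m$-packing when $M\geq m$. One can also refine a packing by choosing a packing inside each of its flats.

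We apply packings to two kinds of \textbf{object} $f$. Each has a size $\sz(f)$, and a restriction $f_\tau$ which is an object of the same kind on $H_m$.
\begin{itemize}
\item[i)] A \textbf{function of type $(A,\phi)$} is some $g=g_c$ with $c=c^\circ$. Its size is $\|g\|_2^2$, and $g_\tau$ is the top part of $g|_\tau$. We also use this last notation for arbitrary $c$; then $(g_c)_\tau=(g_{c^\circ})_\tau$ by~(\ref{eq:restr}).
\item[ii)] A \textbf{coset family} for $(D,d_0)$ is a set $\U$ of pairs $z=(a,\xi)$ with $a$ onto and $P_z\neq\emptyset$. Its size is $\sum_{z\in\U}\mu(P_z)$, which is a fixed positive multiple of $|\U||D|^{-n}$. If $P_z$ meets $\tau=x+\pi H_m$, then $\xi-\partial_ax=\pi\zeta$ for some $\zeta$, and the intersection is $P_{(a\pi,\zeta)}$. We let $\U_\tau$ consist of those resulting pairs $(a\pi,\zeta)$ for which $a\pi$ is onto.
\end{itemize}
In both cases restriction is transitive, and $\int\sz(f_\tau)\,\d\nu\leq\sz(f)$ for every packing. Therefore
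\[\res_m(f):=\inf\Big\{\int\sz(f_\tau)\,\d\nu\ \Big|\ \nu\hbox{ an $m$-packing}\Big\}\]
is non-decreasing in $m$.

\begin{dfn}[Reducibility and satedness]
For a sequence of objects of bounded size, let $\res(f):=\sup_m\lim\res_m(f)$. The sequence is \textbf{reducible} if $\res(f)=0$. It is \textbf{sated} if $\res(f)=\lim\sz(f)>0$. A bounded sequence $c\in\ell^2(A^n)$ is called reducible if $g_{c^\circ}$ is.
\end{dfn}

By Markov's Inequality, $f$ is reducible exactly when for all $m$ and $\eps>0$ there is an $m$-packing on whose flats $\sz(f_\tau)\leq\eps$. For coset families and small $\eps$, this means that $\U_\tau=\emptyset$. Reducibility of functions is preserved under approximation in $\|\cdot\|_2$.

Suppose that \emph{all} bounded sequences of some kind are reducible. Then the packing above exists as soon as $n$ exceeds a threshold depending only on $m$, $\eps$ and a bound on the size. It follows that finitely many objects of such kinds can be reduced by a single packing. One reduces them in turn by successive refinements, discarding the few flats on which some size is much larger than its average.

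Here is our main technical result. Its proof will be completed in Section~\ref{sec:gauss}.

\begin{thm}\label{thm:red}
If $A\neq0$, then every bounded sequence of functions of type $(A,\phi)$ is reducible.
\end{thm}

\begin{lem}\label{lem:sated}
If some bounded sequence of objects is not reducible, then there is a sated sequence of the same kind.
\end{lem}

\begin{proof}
Suppose $\sz(f)\leq C$ and $\beta:=\res(f)>0$. Let $M\to\infty$ so slowly that there are $M$-packings $\nu$ with $\int\sz(f_\tau)\,\d\nu\to\beta$. Refining $\nu$ by nearly optimal $(m+1)$-packings and subdividing gives an $m$-packing. Hence
\[\lim\int\big(\sz(f_\tau)-\res_{m+1}(f_\tau)\big)\,\d\nu\leq\beta-\lim\res_m(f)=:\kappa_m.\]
The integrand is non-negative, and $\kappa_m\to0$.

Fix $m_0$ with $\kappa_{m_0}<\beta/2$. After discarding the flats with $\sz(f_\tau)>2Cm_0$, we can still subdivide $\nu$ into an $m_0$-packing. So the remaining flats contribute more than $\beta/2$ to $\int\sz(f_\tau)\,\d\nu$. It follows that the flats with $\beta/4\leq\sz(f_\tau)\leq2Cm_0$ have mass at least $\beta/(8Cm_0)$.

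Choose $m_j\to\infty$ with $\sum_jj\kappa_{m_j}<\beta/(8Cm_0)$. For each fixed $J$, Markov's Inequality gives one of those flats such that $\sz(f_\tau)-\res_{m_j+1}(f_\tau)\leq1/j$ for all $j\leq J$. Letting $J\to\infty$ slowly gives a sated sequence $f_\tau$.
\end{proof}

\begin{lem}\label{lem:orth}
If $g$ is a sated function and $h$ is a reducible function of the same type, then $\langle g,h\rangle=o(1)$. If $\U$ is a sated coset family and $\U'\subseteq\U$ is reducible, then $\sz(\U')=o(1)$.
\end{lem}

\begin{proof}
Packings that reduce $h$ show that $\lim\|g\|_2^2=\res(g)\leq\lim\|g-th\|_2^2$ for every $t\in\mathbb{C}$. Similarly, $\res(\U)\leq\lim\sz(\U\setminus\U')$.
\end{proof}

The next lemma will be used to construct packings.

\begin{lem}\label{lem:balance}
Let $\eps_m:=1/(m(|H_m|+1))$.
\begin{enumerate}
\item[(1)] If $\nu$ is a non-negative measure on flats of order $m$, and $\int\mu_\tau\,\d\nu$ has density $F$ with $\|F-1\|_1\leq\eps_m$, then $\nu$ dominates an $m$-packing.
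\item[(2)] Let $Z(x)$ and $Y(x,\pi)$ take values in fixed Euclidean spaces. For independent random $x$, $\pi$, $\pi'$, suppose that $(Z(x),Y(x,\pi),Y(x,\pi'))$ converges in law to a triple $(Z,Y,Y')$ in which $Y$ and $Y'$ are conditionally independent given $Z$. Let $W\geq0$ be continuous, with $W(Y(x,\pi))$ invariant under translating $x$ by $\pi H_m$, and suppose that
\[\sfE\big|\sfE(W(Y)\,|\,Z)-1\big|<\eps_m.\]
Then there is an $m$-packing by flats on which $W>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), divide the weight of each flat $\tau$ by $\max(1,\max_\tau F)$. The mass lost is at most
\[\int\sum_{x\in\tau}(1-1/F(x))_+\,\d\nu=|H_m|\,\|(F-1)_+\|_1.\]
For (2), we may truncate $W$ so that it is bounded. Weight the random flat $x+\pi H_m$ by $W$. The invariance gives $F(x)=\sfE_\pi W(Y(x,\pi))$. For bounded continuous $h$, expanding the square gives
\[\|F-h(Z)\|_2^2\to\sfE\big(\sfE(W(Y)\,|\,Z)-h(Z)\big)^2.\]
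Choose $h$ to make this small, and apply (1).
\end{proof}

\section{Reducibility in the presence of structure}

\subsection{Balls and large subgroups}

\begin{lem}\label{lem:ball}
A bounded $c\in\ell^2(A^n)$ supported on a ball is reducible. So is a bounded coset family whose first components lie in a ball.
\end{lem}

\begin{proof}
Let the ball be given by $\psi$, $u$ and $t$. We may assume $Lu=0$. Given $J$, choose mutually disjoint block systems $\pi_1,\ldots,\pi_J$ of order $m$, where each block consists of $L$ coordinates on which $u$ is constant. Any $b$ in the ball satisfies $\psi b\pi_j=0$ for all but at most $t$ values of $j$. For those $j$, the map $b\pi_j$ is not onto. So for some $j$ the partition into cosets of $\pi_jH_m$ shows that $\res_m=O(t/J)$.
\end{proof}

\begin{prop}\label{prop:stab}
Let $S\neq0$ be a finite Abelian group with $LS=0$, and let $\Lambda\leq S^n\times S^n$ satisfy $|\Lambda|\gg|S|^n$. Then there is $s\in S\setminus\{0\}$ such that, for every $m$, some $m$-packing consists of flats $x+\pi H_m$ with the following property:
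\begin{equation}\label{eq:stab}
\forall\gamma\in V_m\ \ \exists\rho\in S^n:\qquad\rho\pi=0\quad\hbox{and}\quad(\rho,\ X\rho+\pi\gamma\otimes s)\in\Lambda.
\end{equation}
\end{prop}

\begin{proof}
Replace $S$ by a non-zero subgroup $S'$ that maximizes $|\Lambda\cap(S')^{2n}|/|S'|^n$, and replace $\Lambda$ by this intersection. Then take any $s\in S\setminus\{0\}$.

\step{Step 1: Solving for $\rho$.} For $x\in H_n$, consider the homomorphism $\Lambda\to S^n:(\rho,\eta)\mapsto\eta-X\rho$. By Lemma~\ref{lem:coset} with $d_0=0$, the average size of its kernel is
\[O\Big(\sum_{S'\leq S}|\Lambda\cap(S')^{2n}|\,|S'|^{-n}\Big)=O(|\Lambda||S|^{-n}).\]
So its image has bounded index for all $x$ outside a set of measure $\eps_m/2$. We discard that set.

For any other $x$, the vectors $v$ for which $v\otimes s$ lies in the image form a bounded-index subgroup of $V_n$. By Smith normal form, it contains a free direct summand $V^0$ of $V_n$ of bounded index. Lifting a basis of $V^0$ gives a homomorphism $N:V_n\to S^n$, depending on $x$, such that
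\[(Nv,\ XNv+v\otimes s)\in\Lambda\qquad\forall v\in V^0.\]

\step{Step 2: Choosing the blocks.} Let $\kappa>0$. We construct a random $\pi$ of order $m$, depending on $x$, with these properties:
\begin{itemize}
\item $\pi V_m\leq V^0$, and $(Nv)(v')=0$ for all $v,v'\in\pi V_m$;
\item the subgroup $U\leq\hat{V_n}$ generated by $\{\psi Nv\,|\ \psi\in\hat{S},\ v\in\pi V_m\}$ satisfies $\sfP(u\in U)\leq\kappa$ for every $u\neq0$.
\end{itemize}

Let $F$ be a rapidly increasing function. By the pigeonhole principle there is $K=O_F(1)$ such that each map $\psi N:V_n\to\hat{V_n}$ has image of size either at most $K$ or at least $F(K)$. Call $\psi$ small or large accordingly. Let $V^1$ be the intersection of $V^0$ with the kernels of $\psi N$ for small $\psi$.

Take a random block system $\beta_1,\ldots,\beta_M$, where $M$ is large in terms of $m$ and the index of $V^1$. By Ramsey's Theorem, some $2Lm$ of these blocks are congruent modulo $V^1$ and have $(N\beta_i)(\beta_j)$ depending only on the sign of $i-j$. Unite them in consecutive groups of $2L$ to obtain $\pi$. Since $L$ divides both $2L$ and $\binom{2L}{2}$, the first property holds, and in fact $\pi V_m\leq V^1$.

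Every non-zero element of $U$ is now one of at most $|S|^M$ sums $\sum_i\psi_iN\beta_i$ in which some $\psi_i$ is large. Fix such a sum and such an $i$. There are at least $\log_LF(K)$ basis vectors whose images under $\psi_iN$ have distinct subset sums: choose each image outside the group generated by its predecessors. Condition on the whole random assignment, except for the choice between `in $\beta_i$' and `in no block' at those coordinates. This shows that the sum takes any given value with probability at most $(1-\frac1{M+1})^{\log_LF(K)}$. Since $M$ depends on $K$ but not otherwise on $F$, a suitable $F$ gives the second property.

\step{Step 3: Balancing.} Put $V':=U^\perp$. This contains $\pi V_m$ and has index at most $|S|^m$. Choose $y=(Y,y')$ uniformly from $x+H(V')$. For $\rho=N\pi\gamma$ we have $\rho|_{V'}=0$, and therefore $Y\rho=X\rho$. So the random flat $y+\pi H_m$ satisfies~(\ref{eq:stab}). A uniform point of this flat has the same law as $y$. By Lemma~\ref{lem:balance}(1), it suffices to prove that
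\begin{equation}\label{eq:bal}
\sfE\Big|\sfE_{y\in x+H(V')}h(y)-\int h\,\d\mu\Big|=O(\sqrt\kappa)\qquad\hbox{whenever }|h|\leq1,
\end{equation}
with an implied constant that does not depend on $\kappa$.

If $Q$ vanishes on $V'$, then the group of periods of $Q$ has index at most $J:=|S|^{2m}$. Let $h'$ be the part of the Fourier expansion of $h$ given by the non-zero $Q$ whose periods have index at most $J$. For such $Q$ and any $V\leq V_n$, the usual evaluation of Gauss sums gives
\[|\sfE_{v\in V}e(Q(v))|^2\in\{0,1,1/2,\ldots,1/J\},\]
with value $1$ exactly when $Q|_V=0$. Let $\sum_{j\leq J}p_jt^j$ be the polynomial that equals $1$ at $1$ and vanishes at the other listed values. Define $F_x$ on $V_n^{2J}$ by
\[F_x(v_1,v_1',\ldots,v_J,v_J'):=\sum_{j\leq J}p_j\,h'\Big(x+\sum_{i\leq j}([v_i]-[v_i'])\Big).\]
Then $F_x$ has mean zero, and $\sfE_x\|F_x\|_2^2=O(1)$. Its average over $(V')^{2J}$ is the quantity inside the modulus in~(\ref{eq:bal}). This average equals $\sum_{u\in U^{2J}\setminus\{0\}}\hat{F_x}(u)$. By Cauchy--Schwarz and Step 2, its mean square given $x$ is at most $|S|^{2Jm}\kappa\|F_x\|_2^2$.
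\end{proof}

For a type $(A,\phi)$ and $\omega=(\rho,\eta)\in A^n\times A^n$, define the \textbf{Weyl operator} on $\ell^2(A^n)$ by
\[(\sigma_\omega c)(b):=e(B(b,\eta))\,c(b+\rho).\]

\begin{cor}\label{cor:stab}
Suppose that $A$ and $D$ are non-zero.
\begin{enumerate}
\item[(1)] If $\Lambda\leq A^{2n}$ has size $\gg|A|^n$, then any bounded common eigenvector $c$ of $(\sigma_\omega)_{\omega\in\Lambda}$ is reducible.
\item[(2)] A coset family contained in a translate of a subgroup $Z\leq D^{2n}$ of size $O(|D|^n)$ is reducible.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take a flat satisfying~(\ref{eq:stab}). Substitute $b+\rho$ for $b$ in~(\ref{eq:restr}), and use
\[\chi_{b+\rho}(x)=\chi_b(x)\chi_\rho(x)e(B(b,X\rho)).\]
This gives $c_\tau(l)=t\,e(-B(l(\gamma),s))c_\tau(l)$, where $t$ does not depend on $l$. So the character $\gamma\mapsto B(l(\gamma),s)$ is the same for all $l$ in the support of $c_\tau$. If the flat has order $mL^2$, we can subdivide it into flats of order $m$ on whose blocks this character vanishes. On those, no such $l$ remains onto, so the top part is zero.

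For (2), apply the proposition with $S=\hat{D}$ and
\[\Lambda:=\{(\rho,\eta)\,|\ \langle a,\eta\rangle=\langle\xi,\rho\rangle\ \ \forall(a,\xi)\in Z\}.\]
If $P_{(a,\xi)}$ meets a flat satisfying~(\ref{eq:stab}), then $\xi=\partial_ax+\pi\zeta$ for some $\zeta$. Hence
\[\langle a,X\rho+\pi\gamma\otimes s\rangle-\langle\xi,\rho\rangle=\langle a\pi(\gamma),s\rangle-\langle x'\otimes d_0,\rho\rangle.\]
The left-hand side is constant on translates of $Z$. So the character $\gamma\mapsto\langle a\pi(\gamma),s\rangle$ is the same for all members that meet the flat, and we subdivide as before.
\end{proof}

\subsection{Coset families and Poisson limits}

\begin{prop}\label{prop:cosets}
If $D\neq0$, then every bounded coset family is reducible.
\end{prop}

Put $N:=|D|^n$. Call a bounded coset family $\U$ \textbf{unstructured} if the following hold:
\begin{itemize}
\item[(U1)] for every $0\neq D'\lneq D$, the fibres of $z\mapsto z\bmod D'$ on $\U$ have size $o(|D'|^n)$;
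\item[(U2)] the measure $N^{-1}\sum_{(a,\xi)\in\U}\delta_a$ is diffuse;
\item[(U3)] $\En(\U)=o(N^3)$;
\item[(U4)] distinct members of $\U$ lie in distinct orbits of $\Aut(D)$.
\end{itemize}

\begin{lem}\label{lem:poisson}
Let $\U$ be unstructured, and partition it into a fixed number of parts $\U_j$. For uniform $x$, the counts $|\{z\in\U_j\,|\ x\in P_z\}|$ converge in law to independent Poisson variables with means $\lim\sz(\U_j)$.
\end{lem}

\begin{proof}
By the method of factorial moments, we must show that
\begin{equation}\label{eq:fact}
\sum\mu(P_{z_1}\cap\cdots\cap P_{z_k})=\prod_{i\leq k}\sz(\U_{j_i})+o(1),
\end{equation}
where the sum is over distinct $z_i\in\U_{j_i}$. Regard the tuple as $\mathbf{z}=(\mathbf{a},\boldsymbol{\xi})\in(D^k)^{2n}$, and let $T\leq D^k$ be generated by its entries. Lemma~\ref{lem:coset}, applied to $D^k$, bounds the summand by $O(|T|^{-n})$.

\step{Step 1.} We show that each proper subgroup $T$ arises from only $o(|T|^n)$ tuples. Given an ordering of the coordinates, let $S_i$ be the set of $i$th entries of those elements of $T$ whose earlier entries vanish. Then $|T|=\prod_i|S_i|$, and $z_i\bmod S_i$ is determined by the earlier members of the tuple. This leaves $O(|S_i|^n)$ choices for $z_i$. By (U1) it leaves $o(|S_i|^n)$ choices unless $S_i\in\{0,D\}$. So we may assume that $S_i\in\{0,D\}$ for all $i$ and all orderings.

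Let $J$ be a minimal set of coordinates such that $T\to D^J$ is not onto. Order the coordinates with $J=\{1,\ldots,h\}$ first. On $T$, each coordinate in $J$ is determined by the others in $J$. Hence $z_1=\theta_2z_2+\cdots+\theta_hz_h$ for automorphisms $\theta_i$ of $D$. The case $h=1$ is impossible because $a_1$ is onto, and $h=2$ is excluded by (U4). If $h\geq3$, fix $z_4,\ldots,z_h$. By Cauchy--Schwarz and (U3), at most $|\U|^{1/2}\En(\U)^{1/2}=o(N^2)$ triples $(z_1,z_2,z_3)$ remain. This gives the required saving.

\step{Step 2.} By (U2), $\mathbf{a}$ is onto for all but $o(N^k)$ tuples. So Lemma~\ref{lem:coset} and Step 1 turn the left-hand side of~(\ref{eq:fact}) into
\[N^{-k}\sum_\Psi\ \sum_{z_1\in\U_{j_1},\ldots,z_k\in\U_{j_k}}e(\langle\boldsymbol{\xi},\Psi\mathbf{a}\rangle)+o(1),\]
where $\Psi=(\Psi_{ij})$ ranges over admissible maps for $D^k$. The block-diagonal $\Psi$ contribute the product in~(\ref{eq:fact}).

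For any other $\Psi$, we may assume that $\beta(d,d'):=\langle d,\Psi_{12}d'\rangle$ is non-zero. By polarizing the admissibility condition, the part of the phase that involves both $z_1$ and $z_2$ is
\[\Omega(z_1,z_2):=\beta(\xi_1,a_2)-\beta(a_1,\xi_2).\]
It suffices to show that
\[\Sigma:=\sum_{z_1,z_2\in\U}f_1(z_1)f_2(z_2)e(\Omega(z_1,z_2))=o(N^2)\qquad\hbox{whenever }|f_1|,|f_2|\leq1.\]
Let $t>1$ be the common index of the left and right kernels of $\beta$. The matrix $e(\Omega)$ on the corresponding quotients is a character table, of operator norm $t^n$. If $t<|D|$, then by (U1) the push-forwards of $f_1$ and $f_2$ to those quotients have squared $\ell^2$-norms $o(N^2/t^n)$. This suffices. If $t=|D|$, two applications of Cauchy--Schwarz give $|\Sigma|^4\leq|\U|^4N\En(\U)=o(N^8)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cosets}]
We use induction on $|D|$. If the result fails, Lemma~\ref{lem:sated} gives a sated family.

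\step{Step 1: Removing structure.} Let $0\neq D'\lneq D$ and $\kappa>0$. There are $O(|D/D'|^n)$ fibres modulo $D'$ of size at least $\kappa|D'|^n$. Since $P_z\subseteq P_{z\bmod D'}$, the inductive hypothesis makes their union reducible. So that union has $o(N)$ members, by Lemma~\ref{lem:orth}. Remove these fibres, with $\kappa\to0$ slowly, to obtain (U1). Lemmas~\ref{lem:orth} and~\ref{lem:ball} give (U2). Lemma~\ref{lem:orth}, Theorem~\ref{thm:bsg} and Corollary~\ref{cor:stab}(2) give (U3). Finally, retain at most one member from each orbit of $\Aut(D)$, losing only a bounded factor. The result is an unstructured subfamily $\U$ with $\lambda:=\lim\sz(\U)>0$. We will show that $\U$ is reducible, contradicting Lemma~\ref{lem:orth}.

\step{Step 2: Translates.} Let $\pi,\pi'$ be independent random block systems of order $m$, and let $\varpi=(\pi,\pi'):V_{2m}\to V_n$. Consider the translates $z-(0,\varpi\zeta)$ for $z\in\U$ and $\zeta\in D^{2m}$. Together they inherit (U1)--(U3). We claim that, with probability $1-o(1)$, deleting $o(N)$ of them puts them in distinct orbits of $\Aut(D)$. In view of (U4), it suffices to show that
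\[\sfE\,\big|\theta\U\cap(\U+(0,\varpi\zeta))\big|=o(N)\qquad\hbox{for }\theta\in\Aut(D)\hbox{ and }\zeta\neq0.\]
The coordinates of $\varpi\zeta$ are i.i.d. Their law charges $0$ and generates a subgroup $D'\neq0$. On a coset of $\{0\}\times(D')^n$, let $\delta_1$ and $\delta_2$ be the densities of $\theta\U$ and $\U$. Then $\delta_2=o(1)$ uniformly, by (U1) or (U2). By Theorem~\ref{thm:hyp}, the expected density of the intersection on this coset is at most $\delta_1^{1/2}\delta_2^{1/s}=o(\delta_1+\delta_2)$. Summing over cosets proves the claim.

\step{Step 3: The limit law.} By Lemma~\ref{lem:coset}, the measure of $P_{z-(0,\varpi\zeta)}$ is either $\mu(P_z)$ or $0$. Which of these holds depends only on $(a\varpi,\zeta)$, and it is the former when $\zeta=0$. Lemmas~\ref{lem:equi} and~\ref{lem:poisson} now show that the counts
\[|\{z\in\U\,|\ a\varpi=l,\ \xi-\partial_ax=\varpi\zeta\}|,\qquad l,\zeta\in D^{2m},\]
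converge to independent Poisson variables with means $\lambda|D|^{-2m}$ or $0$ accordingly.

Let $Y_{l,\zeta}(x,\pi)$, for $l,\zeta\in D^m$, be the analogous counts for $\pi$ alone. Let $Z(x):=|\{z\in\U\,|\ x\in P_z\}|$. In the limit, each of these $Z$ cosets has independent uniform values of $a\pi$ and $a\pi'$. The counts with $\zeta\neq0$, for $\pi$ and for $\pi'$, are independent of these data and of each other. So $Y$ and $Y'$ are conditionally independent given $Z$. Put
\[W:=1\{Y_{l,\zeta}=0\hbox{ whenever }l\neq0\}\cdot|D|^{m\sum_\zeta Y_{0,\zeta}}.\]
Moving $x$ within its flat only permutes the values of $\zeta$ for each $l$, so $W$ is invariant. Given $Z$, the probability that all $Z$ cosets have $a\pi=0$ is $|D|^{-mZ}$. Hence $\sfE(W\,|\,Z)$ is a finite positive constant. After normalizing $W$, Lemma~\ref{lem:balance}(2) gives an $m$-packing on whose flats $W>0$, and therefore $\U_\tau=\emptyset$.
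\end{proof}

\section{Gaussian limits and proof of reducibility}\label{sec:gauss}

\subsection{Consequences of satedness}

Fix a type with $A\neq0$. For subgroups $S,S'\leq A$, let $\|c\|_{S,S'}$ be the maximum over $y\in A^n$ of the operator norm of the matrix
\[\big(c(y+s+s')\big)_{s\in S^n,\ s'\in(S')^n}.\]
In particular, $\|c\|_{A,0}=\|c\|_{0,A}=\|c\|$. Call a bounded sequence $c=c^\circ$ \textbf{pseudorandom} if the following hold:
\begin{itemize}
\item[(R1)] the measure $|c|^2$ is diffuse;
\item[(R2)] $\|c\|_{S,S'}=o(1)$ for all proper subgroups $S,S'$ with $B(S,S')=0$;
\item[(R3)] $\sum_\omega|\langle\sigma_\omega c,c\rangle|^4=o(|A|^n)$.
\end{itemize}
These conditions survive multiplication by a character of $A^n$. They also survive complex conjugation, which replaces $\phi$ by $-\phi$.

\begin{prop}\label{prop:pseudo}
Assume Theorem~\ref{thm:red} for groups smaller than $A$. If $g$ is a sated function of type $(A,\phi)$, then $\|g-g_{c'}\|_2=o(1)$ for some pseudorandom $c'$.
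\end{prop}

\begin{proof}
Write $g=g_c$, with $c=c^\circ$ invariant under $\Aut(A,\phi)$, and normalize so that $\|c\|=1$. Then $\langle g_c,g_f\rangle=|\Aut(A,\phi)|\langle c,f\rangle$. So Lemma~\ref{lem:orth} gives
\begin{equation}\label{eq:perp}
\langle c,f\rangle=o(1)\quad\hbox{for every reducible }f\in\ell^2(A^n).
\end{equation}

\step{Step 1: Small cosets.} Let $0\neq R\leq A$ satisfy $B(R,R)=0$. Put $D:=\hat{R}$ and $d_0:=\phi|_R\in D$. Then $\ell^2(A^n)$ is the orthogonal sum, over $z=(a,\xi)\in D^{2n}$, of the spaces
\[\mathfrak{H}_{R,z}:=\big\{f\,\big|\ f(b)=0\hbox{ unless }B(b,\cdot)|_{R^n}=a,\ \ f(b+\rho)=e(-\langle\xi,\rho\rangle)f(b)\ \forall\rho\in R^n\big\}.\]
For such $b$ and $\rho$, we have $\chi_{b+\rho}(x)=\chi_b(x)e(\langle\partial_ax,\rho\rangle)$. So if $f\in\mathfrak{H}_{R,z}$, then $g_f$ is supported on $P_z$. It follows that $(g_f)_\tau=0$ unless $P_z$ meets $\tau$ and $a\pi$ is onto.

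Let $\Pi_{R,z}$ be the projection onto $\mathfrak{H}_{R,z}$, and define the seminorm
\[\|f\|_\ast:=\max_{R,z}|R|^{n/2}\|\Pi_{R,z}f\|.\]
For fixed $\kappa>0$, let $c'$ be the nearest point to $c$ in the convex set $\{f=f^\circ\,|\ \|f\|_\ast\leq\kappa\}$, and let $c'':=c-c'$. Every $f$ in this set satisfies $|\langle c'',f\rangle|\leq\langle c'',c'\rangle\leq1$. By the Hahn--Banach Theorem,
\[c''=\Big(\sum_{R,z}f_{R,z}\Big)^\circ,\qquad f_{R,z}\in\mathfrak{H}_{R,z},\qquad\sum_{R,z}|R|^{-n/2}\|f_{R,z}\|\leq1/\kappa.\]
The terms with $\|f_{R,z}\|\leq\eps|R|^{-n/2}$ have a sum of squared norm $O(\eps/\kappa)$. For each $R$, the other terms involve only $O(|R|^n)$ values of $z$. Apply Proposition~\ref{prop:cosets} to the resulting coset families simultaneously. This gives packings on which all those other terms have zero top part, regardless of their norms. Since $\eps$ is arbitrary, $c''$ is reducible. Therefore $\|c''\|^2\leq\langle c'',c\rangle=o(1)$.

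Letting $\kappa\to0$ slowly, we obtain $c'$ with $\|c-c'\|=o(1)$ and $\|c'\|_\ast=o(1)$. It still satisfies~(\ref{eq:perp}). For the rest of the proof we normalize it and call it $c$.

\step{Step 2: (R1) and (R2).} Lemma~\ref{lem:ball} and~(\ref{eq:perp}) give (R1). For (R2), let $R:=S\cap S'$. There are three cases.

If $R\neq0$, the matrix defining $\|c\|_{S,S'}$ splits into blocks indexed by the characters of $R^n$. Each block has Hilbert--Schmidt norm at most $|R|^{n/2}\|\Pi_{R,z}c\|$ for some $z$. So $\|c\|_{S,S'}\leq\|c\|_\ast$.

If $R=0$ and $S+S'\neq A$, then the Hilbert--Schmidt norm of that matrix is $o(1)$ by (R1).

Otherwise $A=S\oplus S'$ is an orthogonal sum of two smaller non-zero types. Then $\|c\|_{S,S'}=|\langle c,f\otimes f'\rangle|$ for some unit vectors $f,f'$. We have $g_{f\otimes f'}=g_fg_{f'}$, and the top part of its restriction to $\tau$ is the top part of $(g_f)_\tau(g_{f'})_\tau$. By hypothesis $f$ and $f'$ can be reduced simultaneously. So $f\otimes f'$ is reducible, and~(\ref{eq:perp}) applies.

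\step{Step 3: (R3).} Put $N:=|A|^n$ and $p(\omega):=|\langle\sigma_\omega c,c\rangle|^2$. The operators $N^{-1/2}\sigma_\omega$ form an orthonormal basis for the Hilbert--Schmidt inner product. Apply Parseval's identity to the projections onto $c$ and $\sigma_{\omega'}c$. This shows that $\sum p=N$, and that the Fourier transform of $p$, with respect to the commutator pairing, is $Np$. Consequently
\[\sum_{\omega_1+\omega_2=\omega_3+\omega_4}\ \prod_{i\leq4}p(\omega_i)=N^2\sum_\omega p(\omega)^4.\]
If (R3) fails, this is $\gg N^3$ by Jensen's Inequality. Terms with some $p(\omega_i)<\kappa$ contribute at most $4\kappa N^3$. For small fixed $\kappa$, Theorem~\ref{thm:bsg} therefore applies to $\{p\geq\kappa\}$. It gives a subgroup $\Lambda$ of size comparable to $N$ on which $p$ has average at least some fixed $\beta>0$.

Average the projections onto $\sigma_\omega c$ over $\omega\in\Lambda$. The result is a positive operator $K$ of trace one which commutes with these $\sigma_\omega$ and satisfies $\langle Kc,c\rangle\geq\beta$. Its eigenspaces with eigenvalue at least $\beta/2$ have total dimension at most $2/\beta$, and they carry at least $\beta/2$ of $\|c\|^2$. So $c$ has a projection of norm $\gg1$ onto some irreducible $\Lambda$-invariant subspace of bounded dimension $t$. Since the $\sigma_\omega$ commute up to scalars, a subgroup of $\Lambda$ of index at most $t^2$ acts on this subspace by scalars. That projection of $c$ is reducible by Corollary~\ref{cor:stab}(1), contradicting~(\ref{eq:perp}).
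\end{proof}

\subsection{The moment calculation}

For $T\leq A^k$ and $c_1,\ldots,c_k\in\ell^2(A^n)$, put
\[I(T):=\sum_{(b_1,\ldots,b_k)\in T^n}\ \prod_{i\leq k}c_i(b_i).\]
Let $T_{\leq i}$ be the subgroup of $T$ supported on the coordinates $1,\ldots,i$, and define $T_{<i}$, $T_{\geq i}$ and $T_{>i}$ similarly. Let $S_i$ and $S_i'$ be the $i$th coordinate projections of $T_{\leq i}$ and $T_{\geq i}$.

\begin{lem}\label{lem:trellis}
If no non-zero element of $T$ is supported on a single coordinate, then $|I(T)|\leq\prod_i\|c_i\|_{S_i,S_i'}$.
\end{lem}

\begin{proof}
For $t\in T^n$, let
\[F_i(t):=\sum_{u\in T_{\leq i}^n}\ \prod_{j\leq i}c_j(t_j+u_j).\]
Regard this as a function on $\Sigma_i:=T^n/(T_{\leq i}+T_{>i})^n$. The groups $\Sigma_0$ and $\Sigma_k$ are trivial, with $F_0=1$ and $F_k=I(T)$.

Inside $T^n/(T_{<i}+T_{>i})^n$, the images of $T_{\leq i}^n$ and $T_{\geq i}^n$ are copies of $S_i^n$ and $(S_i')^n$. They meet trivially by hypothesis, and the respective quotients are $\Sigma_i$ and $\Sigma_{i-1}$. On each coset of their sum we have
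\[F_i(t+s')=\sum_{s\in S_i^n}c_i(t_i+s+s')F_{i-1}(t+s),\qquad s'\in(S_i')^n.\]
Summing squares over these cosets gives $\|F_i\|\leq\|c_i\|_{S_i,S_i'}\|F_{i-1}\|$ in the counting norms.
\end{proof}

\begin{prop}\label{prop:wick}
Let $g_i=g_{c_i}$ for $i\leq k$, where each $c_i$ is pseudorandom of type $(A,\phi_i)$ and $\phi_i=\pm\phi$. Then
\[\int g_1\cdots g_k\,\d\mu=\sum_{\mathcal{M}}\ \prod_{\{i,j\}\in\mathcal{M}}\int g_ig_j\,\d\mu+o(1),\]
where $\mathcal{M}$ runs over the perfect matchings of $[k]$.
\end{prop}

\begin{proof}
Call $T\leq A^k$ null if $\sum_i\phi_i(t_i)$ vanishes on $T$. The integral is the sum of $\prod_ic_i(b_i)$ over those $(b_1,\ldots,b_k):V_n\to A^k$ whose image is null. By M\"obius inversion, it is a fixed integer combination of the sums $I(T)$ over null $T$, in which maximal null subgroups have coefficient $1$.

Suppose that $T$ is null and $I(T)\neq o(1)$. Since $c_i=c_i^\circ$, every coordinate projection of $T$ is onto. Also, $T$ is isotropic for $\sum_i\pm B$. It follows that Lemma~\ref{lem:trellis} applies, and that $B(S_i,S_i')=0$. By (R2), we must have
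\begin{equation}\label{eq:all-or-none}
\{S_i,S_i'\}=\{0,A\}\quad\hbox{for every $i$ and every ordering of the coordinates}.
\end{equation}

For one ordering, let $J:=\{i\,|\ S_i=A\}$. The last non-zero entry of any non-zero $t\in T$ lies in $J$, and its first lies in $J^c$. Moreover $|T|=\prod_i|S_i|=\prod_i|S_i'|$. Thus $T$ is the graph of an isomorphism $\Theta=(\theta_{ij}):A^J\to A^{J^c}$. Given $i\in J^c$ and $j\in J$, reorder the coordinates so that those after $i$ are exactly $J\setminus\{j\}$. Then $S_i$ is the image of $\theta_{ij}$. So~(\ref{eq:all-or-none}) shows that each $\theta_{ij}$ is either zero or invertible.

Suppose that $\theta_{ij}$ and $\theta_{i'j}$ are both invertible, with $i\neq i'$. Regard $C:=(\bigotimes_{h\in J^c}c_h)\circ\Theta$ as a matrix, with rows indexed by $b_j$ and columns by the other variables. Then $|I(T)|=O(\|C\|_{\mathrm{op}})$. Since $T$ is isotropic, $\Theta$ transforms the Weyl operator $\sigma_{(\rho,\eta)}$ in the $j$th variable into $\bigotimes_h\sigma_{(\theta_{hj}\rho,\pm\theta_{hj}\eta)}$. Expanding $CC^\ast$ in the basis of Weyl operators gives
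\[\|C\|_{\mathrm{op}}^4\leq\mathrm{tr}\big((CC^\ast)^2\big)=|A|^{-n}\sum_{\rho,\eta}\ \prod_{h\in J^c}\big|\langle\sigma_{(\theta_{hj}\rho,\pm\theta_{hj}\eta)}c_h,c_h\rangle\big|^2.\]
Bound all factors except those for $i$ and $i'$ by $O(1)$. Cauchy--Schwarz and (R3) then show that this is $o(1)$, a contradiction.

Therefore each column of $\Theta$ has exactly one non-zero block. So $T$ is a direct sum, over a perfect matching, of null graphs of automorphisms. Such subgroups are maximal null subgroups. Since $\int g_ig_j\,\d\mu$ is the sum of $I(\cdot)$ over null graphs in $A^2$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
We use induction on $|A|$. By Lemma~\ref{lem:sated} and Proposition~\ref{prop:pseudo}, it suffices to show that $g=g_c$ is reducible when $c$ is pseudorandom. Fix $m$. Put $Z:=g(x)$, and for each character $Q$ of $H_m$ let
\[Y_Q(x,\pi):=\sum_{\phi\circ b\pi=Q}c(b)\chi_b(x).\]
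These are the Fourier coefficients of $g$ on $x+\pi H_m$, and $\sum_QY_Q=Z$. Write $Y_Q'$ for $Y_Q(x,\pi')$.

\step{Step 1: The limit law.} For fixed $\pi$ and $\pi'$, each $Y_Q$ or $Y'_Q$ is a bounded linear combination of functions $g_{c\psi}$, where $\psi$ is a character of $A^n$. So Proposition~\ref{prop:wick} applies to all their mixed moments.

The second moments are integrals of functions of $(b\pi,b\pi')$ against measures $c(b)\overline{c(\theta b)}$ or $c(b)c(\theta b)$, where $\phi\circ\theta=\phi$ or $\phi\circ\theta=-\phi$ respectively. These measures are diffuse by (R1). Let $p(Q)$ be the probability that $\phi\circ l=Q$ for uniform $l\in A^m$, and let $s:=\lim\int|g|^2$ and $s':=\lim\int g^2$. If $s'\neq0$, then $p(-Q)=p(Q)$. By Lemma~\ref{lem:equi}, the pair $(Y,Y')$ converges in law to a centred Gaussian vector with
\begin{align*}
\sfE\,Y_Q\overline{Y_{Q'}}&=s\,p(Q)1_{Q=Q'},&\sfE\,Y_QY_{Q'}&=s'p(Q)1_{Q=-Q'},\\
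\sfE\,Y_Q\overline{Y'_{Q'}}&=s\,p(Q)p(Q'),&\sfE\,Y_QY'_{Q'}&=s'p(Q)p(Q').
\end{align*}
Hence the vector $(Y_Q-p(Q)Z)_Q$ is independent of $(Z,Y')$. So $Y$ and $Y'$ are conditionally independent given $Z$. Also, $Y_0$ is independent of $(Y_Q)_{Q\neq0}$, and has the law of $\sqrt{p(0)}\,Z$ with $p(0)>0$.

\step{Step 2: Reweighting.} Let $h_0$ be a continuous version of the density of the law of $Z$ with respect to that of $Y_0$. Let $h_1\geq0$ be a continuous function of $(|Y_Q|)_{Q\neq0}$ which has expectation $1$ and vanishes unless $\sum_{Q\neq0}|Y_Q|\leq\eps$. Such a function exists because $0$ lies in the support of any centred Gaussian law. The weight $W:=h_0(Y_0)h_1$ is constant on flats.

After reweighting by $W$, the variable $Y_0$ has the original law of $Z$. The variable $Z$ is then $Y_0$ plus an independent error of modulus at most $\eps$, which lies in the linear support of that Gaussian law. So the law of $Z$ changes by an amount that tends to $0$ with $\eps$ in total variation. Equivalently, $\sfE|\sfE(W\,|\,Z)-1|\to0$ as $\eps\to0$. For small $\eps$, Lemma~\ref{lem:balance}(2) now gives an $m$-packing on whose flats
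\[\sz(g_\tau)\leq\sum_{Q\neq0}|Y_Q|^2\leq\eps^2.\qedhere\]
\end{proof}

\section{Proof of recurrence}

\subsection{Exchangeable spectral measures}

Let $\Delta:=\bigcup_n\Delta_n$. For $\theta\in\bbT^\Delta$, write $\theta\langle\alpha\rangle=\sum_{i\in\alpha}\theta_i+\sum_{i<j\in\alpha}\theta_{ij}$. Fix $0<p<1$, and let
\[\lambda_n(\theta):=\sfE\,e(\theta\langle\alpha\rangle),\]
where $\alpha$ includes each element of $[n]$ independently with probability $p$. In this subsection, limits are ordinary ones.

We use two standard facts about exchangeability~\cite{Ald}. Almost surely, an exchangeable $\bbT$-valued sequence that tends to $0$ is identically $0$. Almost surely, if an exchangeable partition of $\bbN$ has finitely many classes, then they are all infinite.

\begin{lem}\label{lem:spec}
Let $\sigma$ be a finite measure on $\bbT^\Delta$ which is invariant under finitary permutations of $\bbN$. Then $\sigma$-a.e.\ $\theta$ either satisfies $\lambda_n(\theta)\to0$ or has the form
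\[\theta\langle\alpha\rangle=\phi\Big(\sum_{i\in\alpha}b_i\Big).\]
Here $(A,\phi)$ is a type for some modulus, and the sequence $(b_i)$ generates $A$ and takes each of its values infinitely often. In the second case $\theta$ has finite order, and if $L\theta=0$ then the modulus may be taken to be $L$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the group of finitely supported integer vectors $v$ such that $\sum_iv_i\theta_{ik}\to0$ as $k\to\infty$. Almost surely, for $v\in\Lambda$ this sum vanishes for every $k$ outside the support of $v$. Let $A$ be the quotient by $\Lambda$, and let $b_i\in A$ be the image of the $i$th basis vector.

Let $\beta,\beta'$ be independent random subsets of $[t]$, with the same parameter $p$, and put $v:=1_\beta-1_{\beta'}$. Cauchy--Schwarz gives
\[|\lambda_n(\theta)|^2\leq\sfE\prod_{t<k\leq n}\Big|1-p+p\,e\Big(\sum_iv_i\theta_{ik}\Big)\Big|.\]
Therefore $\limsup_n|\lambda_n|^2\leq\sfP(\sum_{i\in\beta}b_i=\sum_{i\in\beta'}b_i)$ for every $t$.

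Suppose that $\lambda_n\not\to0$. Then the $b_i$ take only finitely many values, since otherwise an infinite subsequence would have distinct subset sums. Each value therefore occurs infinitely often, and so must have finite order. Thus $A$ is finite, and $\theta_{ij}=B(b_i,b_j)$ for a non-degenerate symmetric bilinear form $B$ on $A$.

Choose a quadratic form $q$ with polarization $B$. To construct one, decompose $A$ into cyclic groups and halve $B(a,a)$ at each generator $a$, taking the half of odd order when $a$ has odd order. Then
\[\theta\langle\alpha\rangle=q\Big(\sum_{i\in\alpha}b_i\Big)+\sum_{i\in\alpha}(\theta_i-q(b_i)).\]
Expand $e(q)$ in characters of $A$. This writes $\lambda_n$ as a finite combination of products over $i\leq n$. Since $\lambda_n\not\to0$, some $a_0\in A$ satisfies
\[\theta_i-q(b_i)-B(b_i,a_0)\to0.\]
Hence the exchangeable sequence $2|A|\theta_i$ tends to $0$, and so vanishes. The pairs $(b_i,\theta_i)$ now take finitely many values, each infinitely often. So the displayed sequence is identically zero.

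Finally, every element of $A$ is a sub-sum of the $b_i$. So $L\theta=0$ implies $L\phi=0$, and hence $LB=0$ and $Lq=0$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem B]
Let $G_n:=(\bbZ/L\bbZ)^{\Delta_n}$, and call a subset \textbf{free} if it contains no pair as in the theorem. A block system $\beta_1,\ldots,\beta_m$ gives an embedding $G_m\to G_n$ that sends $\langle\alpha\rangle$ to $\langle\bigcup_{j\in\alpha}\beta_j\rangle$. Call the cosets of its image \textbf{$G$-flats}, and define packings by them as before. Free sets restrict to free sets on $G$-flats. So the largest density of a free subset of $G_n$ decreases to a limit $\delta$. Suppose that $\delta>0$.

\step{Step 1: An extremal sequence.} Define the complexity of a character $\theta$ of $G_n$ to be the least order of a finite Abelian group with a symmetric bilinear form $B'$ and elements $b'_i$ such that $\theta_{ij}=B'(b_i',b_j')$ for $i\neq j$. Restriction to a $G$-flat cannot increase complexity. Let $f_{\geq j}$ be the part of a function $f$ of complexity at least $j$. Then every packing satisfies
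\begin{equation}\label{eq:mono}
\int\|(f|_\tau)_{\geq j}\|_2^2\,\d\nu\leq\|f_{\geq j}\|_2^2.
\end{equation}
Put $\Phi(f):=\sum_{j\geq1}2^{-j}\|f_{\geq j}\|_2^2$. Among sequences of indicator functions $f$ of free sets with $n\to\infty$ and densities tending to $\delta$, choose one that minimizes $\lim\Phi(f)$. The minimum is attained, by a diagonal argument.

Consider any $m$-packings $\nu$ by $G$-flats with $m\to\infty$. The restrictions of $f$ all have density at most $\delta+o(1)$, and their average density tends to $\delta$. So their densities tend to $\delta$ in probability. Minimality therefore gives
\begin{equation}\label{eq:min}
\lim\int\Phi(f|_\tau)\,\d\nu\geq\lim\Phi(f).
\end{equation}

\step{Step 2: A non-trivial type.} Average the spectral measure $|\hat{f}|^2$ over permutations of $[n]$, and take a weak limit $\sigma$ on $\bbT^\Delta$. Then $\sigma\{0\}\geq\delta^2$, and freeness gives $\int e(\theta\langle\alpha\rangle)\,\d\sigma=0$ for every non-empty $\alpha$. So Lemma~\ref{lem:spec} gives a type $(A,\phi)$ with $A\neq0$ which occurs with positive measure.

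By countable additivity, we can fix $t\in\bbN$ and $w\in V_t$ such that the following set $\E$ has $\sigma(\E)>0$. It consists of those $\theta$ represented by $\phi$ and a sequence $b$ such that $\sum_{k\leq t}w_kb_k=a_0$, and such that $b$ is onto on each of two disjoint subsets of $[t]$. The rows of $(\theta_{ij})$ between those two subsets generate a group of order $|A|$. So for $M\geq t$, members of $\E$ restrict to characters of $G_M$ of complexity exactly $|A|$.

Let $f'$ be the restriction of $f$ to a uniformly random $G$-flat with $M$ singleton blocks. Let $g$ be the part of $f'$ whose frequencies are restrictions of members of $\E$. If $M\to\infty$ slowly, then $\lim\sfE\|g\|_2^2\geq\sigma(\E)$.

\step{Step 3: Reducing that type.} Index the coordinates of $V_{M-t}$ by $t+1,\ldots,M$. Define a homomorphism $\iota:H_{M-t}\to G_M$ by
\[(\iota x)_{\{i\}}:=X_{ii},\qquad(\iota x)_{\{i,j\}}:=X_{ij},\qquad(\iota x)_{\{k,i\}}:=w_k(x_i'-X_{ii})\]
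for $k\leq t<i,j$, with all other coordinates zero. Then $\iota[1_\alpha]=\langle\alpha\rangle$. For $\theta\in\E$ we have $\theta_i=q(b_i)+B(b_i,a_0)$ and $\sum_kw_k\theta_{ki}=B(b_i,a_0)$, and hence
\[\theta(\iota[v])=\phi\Big(\sum_{i>t}v_ib_i\Big).\]
So for each $y\in G_M$, the function $x\mapsto g(y+\iota x)$ has the form $g_c$ for the type $(A,\phi)$. The average over $y$ of its squared norm is at most $1$.

Apply Theorem~\ref{thm:red} to the top parts of these functions, discarding the few $y$ for which the norm is large. Push the resulting packings forward by $x\mapsto y+\iota x$, and average over $y$. The image of a flat is a union of $G$-flats with the same block system, because $\iota[1_\alpha]=\langle\alpha\rangle$. We thus obtain $m$-packings of $G_M$ by $G$-flats, with $m\to\infty$ slowly. On these, $g$ is a combination of characters of complexity less than $|A|$, up to an error of mean square $o(1)$.

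Combine these with the random flat from Step 2 to obtain packings $\nu$ of $G_n$. Since $g$ is an orthogonal summand of $f'_{\geq|A|}$, they satisfy
\[\lim\int\|(f|_\tau)_{\geq|A|}\|_2^2\,\d\nu\leq\lim\|f_{\geq|A|}\|_2^2-\sigma(\E).\]
Together with~(\ref{eq:mono}) for the other values of $j$, this contradicts~(\ref{eq:min}).
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that the theorem fails for some $\delta$, and for each $r$ take a counterexample with $c=1/r$. By~(\ref{eq:vip}), it gives an action of $\bbZ^{\Delta_r}$ in which $\langle\alpha\rangle$ acts as $T^{v(\alpha)}$. Take the joint law of the translates of $1_E$, average it over permutations of $[r]$, and pass to a weak limit. With $\Gamma:=\bigoplus_\Delta\bbZ$, this gives a measure $\mu$ on $\{0,1\}^\Gamma$ which is invariant under the shift action $T$ and under finitary permutations of $\bbN$. The set $E:=\{x\,|\ x_0=1\}$ has measure at least $\delta$, and
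\[\mu(E\cap T^{\langle\alpha\rangle}E)=0\qquad\forall\alpha\neq\emptyset.\]

Let $\Sigma_L$ be the factor of $L\Gamma$-invariant sets, and let $g:=\sfE_\mu(1_E\,|\,\bigvee_L\Sigma_L)$. The spectral measure of $1_E-g$ is permutation-invariant and gives no mass to characters of finite order. By Lemma~\ref{lem:spec}, it follows that
\[\sfE_\alpha\int g\cdot(g\circ T^{\langle\alpha\rangle})\,\d\mu\to0\qquad\hbox{as }n\to\infty,\]
where $\alpha\subseteq[n]$ is random with any fixed parameter $p\in(0,1)$.

Choose $\kappa>0$ with $\mu\{g>\kappa\}>0$. By martingale convergence, there are $L\geq2$ and $F\in\Sigma_L$ such that $\mu(F)>0$ and $\mu(g>\kappa\,|\,\Sigma_L)>2/3$ on $F$. The integral above is at least $\frac13\kappa^2\mu(F\cap T^{\langle\alpha\rangle}F)$. Hence
\begin{equation}\label{eq:last}
\sfE_\alpha\,\mu(F\cap T^{\langle\alpha\rangle}F)\to0\qquad\hbox{for every }p\in(0,1).
\end{equation}

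Let $m$ be given by Theorem B for this $L$ and the density $\mu(F)/2$. Any block system $\beta_1,\ldots,\beta_m$ makes $G_m$ act on the factor $\Sigma_L$. For a set of points of measure at least $\mu(F)/2$, the visit times to $F$ have density at least $\mu(F)/2$ in $G_m$. Those sets of visit times are not free, so
\[\sum_{\emptyset\neq J\subseteq[m]}\mu\big(F\cap T^{\langle\bigcup_{j\in J}\beta_j\rangle}F\big)\geq\frac{\mu(F)}{2|G_m|}.\]
Now average over a random block system in $[n]$. Each union $\bigcup_{j\in J}\beta_j$ is a random set with parameter $p=|J|/(m+1)$, so this contradicts~(\ref{eq:last}).
\end{proof}

\end{document}
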